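\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\title{The Number of Winding Partitions in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
Sch\"oneborn and Ziegler showed that the topological Tverberg conjecture is equivalent to a Winding Number Conjecture. In each dimension $d\ge3$ the two problems even have the same minimal number of solutions. For $d=2$ they left open both the equivalence and the comparison of the two numbers.

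We determine both planar numbers up to a subexponential factor. Every drawing of $K_{3q-2}$ has at least $((q-1)!)^2e^{-o(q)}$ winding partitions, whether or not $q$ is a prime power. Sierksma's configuration has $((q-1)!)^2$. In particular, both conjectures hold in the plane for all large~$q$.
\end{abstract}

\section{Introduction}

The planar case of Tverberg's theorem \cite{Tv} goes back to Birch \cite{Bi}.

\begin{theorem}[Tverberg Theorem in the plane]
Every set of $3q-2$ points in $\R^2$ splits into $q$ parts whose convex hulls share a point.
\end{theorem}

This paper asks how many such splittings survive when the segments between the points are replaced by arbitrary curves.

\subsection{Tverberg partitions and winding partitions}

A \emph{Tverberg partition} for a continuous map $\Delta_{(d+1)(q-1)}\to\R^d$ is a set of $q$ disjoint faces whose images share a point. The topological Tverberg conjecture predicted that one always exists. This is true for prime powers $q$ \cite{BSS,Oz,Vo}. For all other $q$ it fails in high dimensions \cite{MW,BFZ}, for instance if $d\ge2q+1$ \cite{AMSW}.

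The main theorem of Sch\"oneborn and Ziegler \cite{SZ} is that, for each $q$, the conjecture is equivalent to a statement about winding numbers of maps of the $(d-1)$-skeleton. For $d=2$ that statement concerns \emph{drawings}, that is, continuous maps $K_{3q-2}\to\R^2$.

\begin{definition}[Winding partitions]
A \emph{winding partition} for a drawing $f$ is a set of $q$ disjoint vertices, edges and triangles for which there is a point $p$ with the following property. Each of the $q$ parts either contains $p$ in its image, or is a triangle with nonzero winding number around $p$. The partition is \emph{odd} if $p$ can be chosen so that these winding numbers are odd.
\end{definition}

\begin{conjecture}[Winding Number Conjecture in the plane \cite{SZ}]\label{wnc}
Every drawing of $K_{3q-2}$ has a winding partition.
\end{conjecture}

In \cite{SZ} this is derived from the topological Tverberg conjecture for $d=3$, which proves it for prime powers. Whether it is equivalent to the case $d=2$ is left open there. For the other values of $q$ the planar problem is posed in the survey \cite[Sect.~2.3]{Sk}. Frick and Sober\'on \cite{FS} studied the version with $3q$ vertices; their argument for general $q$ is incomplete, as their erratum explains.

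\subsection{How many winding partitions are there?}

Let $W(q)$ be the minimal number of winding partitions for a drawing of $K_{3q-2}$. Let $T(q)$ be the minimal number of Tverberg partitions for a continuous map $\Delta_{3q-3}\to\R^2$. A winding partition for the $1$-skeleton is a Tverberg partition \cite[Sect.~3]{SZ}. Together with Sierksma's configuration, which consists of three clusters of $q-1$ points around one further point, this gives
\[
W(q)\ \le\ T(q)\ \le\ ((q-1)!)^2 .
\]
The planar case of Sierksma's conjecture, in the form considered in \cite[Sect.~4]{SZ}, is that equality holds throughout. For $d\ge3$ the analogues of $W$ and $T$ coincide \cite[Cor.~4.2]{SZ}, but that proof does not work in the plane.

For prime powers, lower bounds are due to Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{VZ} and to Hell \cite{He}. From these, \cite{SZ} obtains $W(q)\ge((q-1)!)^{-2}(q/(a+1))^{2(q-1)}$ when $q$ is the $a$-th power of a prime. For recent progress on the number of Tverberg partitions see \cite{BB,So,As}. All these bounds concern prime powers or affine maps. Our main result needs neither hypothesis.

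\begin{theorem}\label{main}
For every $\eta>0$ there is a $q_0$ such that for all $q\ge q_0$, every drawing of $K_{3q-2}$ has at least
\[
e^{-\eta q}\,((q-1)!)^2
\]
winding partitions. For drawings in general position the same bound holds for odd winding partitions.
\end{theorem}

\begin{corollary}
The Winding Number Conjecture and the topological Tverberg conjecture hold in the plane for all sufficiently large $q$. Both $W(q)$ and $T(q)$ are of the form $((q-1)!)^2e^{-o(q)}$.
\end{corollary}

\begin{remark}
This falls short of Sierksma's conjecture by the factor $e^{-o(q)}$. We do not estimate $q_0$, and the proof says nothing about small cases such as $q=6$.
\end{remark}

\subsection{Plan of the proof}

Section~\ref{sec:slide} shows how to turn families of triangles that wind around a point into winding partitions. Section~\ref{sec:count} counts such families, starting from a fractional one. It combines the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} with the entropy of a random greedy process, as in Cuckler and Kahn \cite{CK} and Kwan, Safavi and Wang \cite{KSW}.

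Section~\ref{sec:red} provides the topological obstruction. It adapts Gromov's proof \cite{Gr} of the topological Boros--F\"uredi theorem, in Karasev's form \cite{Ka}, to a measure that varies with the point. The constant $2/9$ of that theorem is what produces the sharp growth rate.

These tools suffice unless, seen from some point, the drawing resembles three equal clusters. There the exact sizes of the clusters matter. Section~\ref{sec:three} handles this case by an index argument modulo~$2$.

\section{Sliding to a winding point}\label{sec:slide}

Put $k=q-1$ and $n=3k+1$, and let $V$ be the vertex set of $K_n$. We fix constants
\[
10^{-4}=\tau\gg\eta\gg\delta\gg\eps\gg\gamma\gg\zeta\gg\zeta_0\gg 1/k,\qquad L=\delta^{-4},
\]
each sufficiently small in terms of the earlier ones. The symbol $\eps'$ stands for any quantity that tends to $0$ with $\eps$; it may change from line to line. The notation $o(\cdot)$ refers to $k\to\infty$.

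\subsection{Drawings in general position}

A piecewise linear drawing is \emph{in general position} if the vertices have distinct images, no edge passes through a vertex, and all other multiple points are transversal crossings of two arcs. A sufficiently small perturbation of a drawing creates no new winding partitions \cite[Lemma~3.3]{SZ}. Since $(k!)^2=k^{2k}e^{-2k+o(k)}$ and $\eta$ is arbitrary, Theorem~\ref{main} follows once we refute this standing assumption:
\begin{equation}\label{few}
\text{$f$ is in general position and has fewer than $k^{2k}e^{-2k-2\eta k}$ odd winding partitions.}\tag{$*$}
\end{equation}

Choose disjoint closed discs $B_x$ around the points $f(x)$ that meet the drawing only in initial segments of the edges at $x$. Then choose $r>0$ so that every disc of radius $3r$ either lies in some $B_x$, or contains no vertex and meets at most two edges. Such discs are called \emph{small}. The \emph{special} vertices of a small disc are $x$ in the first case, and the ends of the edges it meets in the second.

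A point $p$ is \emph{free} if it is not on the drawing. A cycle is \emph{odd} or \emph{even} at $p$ according to its winding number, and triples of vertices are regarded as triangles. The parity of a triple without special vertices is constant on a small disc. A \emph{factor} of a vertex set is a partition of it into odd triples.

A \emph{cochain at $p$} is a function $\theta$ from the edges to $\Z/2$ whose sum over each cycle is the parity of that cycle. Counting crossings with a ray from $p$ gives one. The others arise by \emph{switching} at vertices, that is, by adding $1$ on all edges at a vertex. Any four vertices span an even number of odd triples. This gives the \emph{exchange rule}: if $S$ is an odd triple and $x\notin S$, then $x$ forms an odd triple with one or three of the edges of $S$.

\begin{lemma}[Sliding Lemma]\label{slide}
Let $p$ be free, and let $E$ be a set of edges that contains three disjoint odd triangles. Then there are disjoint edges $e,e'\in E$ and a point $p'$ such that, with $V'=V\setminus(e\cup e')$,
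\begin{itemize}
\item $p'$ lies on no edge within $V'$,
\item the cycles of $E$ within $V'$ have the same parity at $p'$ as at $p$, and
\item every factor of $V'$ at $p'$ extends to an odd winding partition.
\end{itemize}
\end{lemma}

\begin{proof}
Walk from $p$ along a generic path until it first meets an edge $e\in E$. Follow $e$ towards one of its ends. Stop at the first crossing with an edge $e'\in E$ disjoint from $e$, or at the end if there is no such crossing. Call this point $p'$. No edge of $E$ disjoint from $e$ was met earlier.

At a crossing, add $e$ and $e'$ to the factor. Otherwise $p'=f(z)$, where $e=zz'$. One of the three triangles is disjoint from $e$ and is still odd. By the exchange rule it has an edge $e'$ that forms an odd triple with $z'$. Add this triple and $\{z\}$ to the factor.
\end{proof}

\subsection{Gadgets}

\begin{definition}[Cliques, forks and gadgets]
Fix a free point. A \emph{clique} is a $4$-set whose triples are all odd. A \emph{fork} is a tuple $(x;u,u';y,z)$ of distinct vertices such that $uyz$, $u'yz$ and the $4$-cycle $xuyu'$ are odd. The $4$-cycle $xuzu'$ is then odd too.

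A \emph{gadget} is a vertex set with \emph{marked} edges, of one of two kinds.
\begin{itemize}
\item It consists of four parts of sizes $4,4,4,5$, and each transversal is a clique. The edges between different parts are marked.
\item It consists of a vertex $x$, a part $U=U_0\cup U_1$ with $|U_0|=|U_1|=4$, and parts $Y,Z$ of size $7$, and each tuple in $\{x\}\times U_0\times U_1\times Y\times Z$ is a fork. The edges from $x$ to $U$ and those between different parts $U,Y,Z$ are marked.
\end{itemize}
\end{definition}

Gadgets are found by supersaturation \cite{ES}: given $c>0$ and integers $h,t$, there is a $c'>0$ such that, for large $n$, any $cn^h$ ordered $h$-tuples of distinct vertices include at least $c'n^{ht}$ products of $h$ disjoint $t$-sets.

\begin{lemma}\label{gadget}
Let $G$ be a gadget, let $e,e'$ be disjoint marked edges, and let $v\notin G$.
\begin{itemize}
\item[\rm(a)] $G\setminus e$ has a factor.
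\item[\rm(b)] $G\cup\{v\}$ has a factor.
\item[\rm(c)] $G\setminus(e\cup e')$ has a factor after deletion of a suitable vertex.
\end{itemize}
Each statement remains true at any point where parities on the set in question are defined and its marked cycles have kept their parities.
\end{lemma}

\begin{proof}
A set of $3m$ vertices divided into parts of size at most $m$ splits into triples that meet no part twice. This gives (a) and (c) for the first kind; in (c), delete a vertex of a largest part.

Consider the second kind, and assume that at least two vertices remain in each of $U_0$ and $U_1$. Take $u\in U_0$, $u'\in U_1$ and $y\in Y$. One of $xuy$, $xu'y$ is odd, and the same holds with $Z$ in place of $Y$. Also, one of $xuu'$, $yuu'$ is odd. If it is the latter, we use it together with an odd triple $xu''z$, where $u''\in U$ and $z\in Z$. So, up to one vertex from each of $U,Y,Z$, we can cover $x$ together with a vertex of $U$ and one more vertex from any prescribed part.

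If $x\in e$, then (a) is clear. Otherwise prescribe the part that $e$ misses; the remaining parts have equal sizes. For (c) we may assume $x\notin e'$. Treat $e$ as before, and delete a vertex from the part that $e'$ misses.

For both kinds, $v$ forms an odd triple with some marked edge by the exchange rule. So (b) follows from (a).
\end{proof}

\begin{corollary}\label{two}
Let $G_1,G_2$ be disjoint gadgets at a free point, and suppose that $V\setminus(G_1\cup G_2)$ has $M$ factors there. Then $f$ has at least $M/n^{O(1)}$ odd winding partitions.
\end{corollary}

\begin{proof}
Fix one of the factors. Apply Lemma~\ref{slide} to its edges together with the marked edges. If $e$ or $e'$ lies in a triple of the factor, the third vertex of that triple is left over. A gadget containing exactly one of $e,e'$ is dealt with by Lemma~\ref{gadget}(a). A gadget containing both leaves one vertex over, by (c). In every case there are as many leftover vertices as untouched gadgets, so (b) completes a factor of $V'$.

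The resulting winding partition contains all but at most two triples of the original factor. Hence it arises from at most $n^{O(1)}$ factors.
\end{proof}

\section{Counting factors}\label{sec:count}

For nonnegative weights $\mu$ on triples, write
\[
\partial\mu(x)=\sum_{S\ni x}\mu(S),\qquad D(\mu)=\frac1k\sum_S\mu(S)\log\bigl(k^2\mu(S)\bigr).
\]
The function $D$ is convex. A \emph{coloring} has three classes. A triple is \emph{rainbow} if it meets all three, and a \emph{cross edge} joins different classes.

\begin{lemma}[Counting Lemma]\label{count}
Fix a constant $C$. Let $H$ be a set of triples on $N$ vertices, where $3\mid N$ and $k\le N\le n$. Let $\mu:H\to[0,C/k^2]$ satisfy $|\partial\mu(x)-1|\le C/k$ for all but at most $C$ vertices.

Suppose that for some $s\le C$ every triple $S$ has at least $N^{3s}/C$ \emph{absorbers}. These are sequences of $s$ triples of $H$, each of weight at least $1/(Ck^2)$, disjoint from each other and from $S$, whose union together with $S$ has a perfect matching in $H$. If $H$ consists of rainbow triples for a coloring with equal classes, this is required only for rainbow $S$.

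Then $H$ has at least $\exp\bigl(\tfrac{2N}3(\log k-1)-kD(\mu)-o(k)\bigr)$ perfect matchings.
\end{lemma}

\begin{proof}
Implied constants may depend on $C$. Set the exceptional vertices aside. Choose disjoint triples one at a time, each with probability proportional to $\mu$ among the triples still available. Let $U_i$ be the uncovered set after $i$ steps, and put $s_i=|U_i|/|U_0|$.

\emph{Step 1: The process stays regular.} Let $\omega$ be $k^2\mu$ or $k^2\mu\log(k^2\mu)$, extended by zero. For the bounded functions $h=\omega(x,y,\cdot)$, let $a_i(h)$ be the average of $h$ on $U_i$, and put
\[
\rho_i=1/k+\max_h|a_i(h)-a_0(h)|.
\]
Averaging over one variable at a time shows that the average of $\omega(x,\cdot,\cdot)$ on $U_i^2$ is within $2\rho_i$ of its initial value. So all weighted degrees within $U_i$ are $s_i^2(1+O(\rho_i))$.

While $\rho_i$ is small, one step therefore changes $a_i(h)$ by $O(1/|U_i|)$, with conditional mean $O(\rho_i/|U_i|)$. By Azuma's inequality, outside an event of probability $\exp(-N^{\Omega(1)})$, all martingale parts stay below $N^{-1/3}$ as long as $|U_i|\ge N^{0.9}$. Gronwall's inequality then gives $\rho_i=O(N^{-1/3})\,s_i^{-O(1)}$. Hence, for some constant $c>0$, the process reaches $|U_i|\le N^{1-c}$ with $\rho_i\le N^{-1/4}$ throughout. We stop there, after $m=N/3-O(N^{1-c})$ steps.

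\emph{Step 2: The rest is absorbed.} Group the first $c'N$ steps into blocks of length $s$, for a small constant $c'$. During these steps at most half of the absorbers of a given $S$ become unavailable. So each block is an absorber for $S$ with conditional probability bounded below. Outside an event of exponentially small probability, every $S$ has $\Omega(N)$ absorbing blocks. Split the uncovered and the exceptional vertices into triples, rainbow ones in the colored case, and absorb these with distinct blocks.

\emph{Step 3: Entropy.} As long as the estimates of Step~1 hold, step $i+1$ has conditional entropy
\[
\log(s_i^3N/3)+2\log k-\tfrac{3k}{N}D(\mu)+o(1).
\]
The failures are too rare to affect the total. Sum over $i$, use $\int_0^1\log s\,ds=-1$, and subtract $\log m!$ for the order of the triples. This gives the stated bound for the matchings produced by successful runs. Absorption changes $O(N^{1-c})$ triples, so it identifies at most $e^{o(k)}$ of these matchings.
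\end{proof}

For almost complete tripartite systems, the next lemma supplies the weights.

\begin{lemma}\label{balance}
Let $x_1,x_2,x_3$ be independent random variables with finite ranges. Let $h(x_1,x_2,x_3)\in\{0,1\}$ satisfy $\E h\ge1-\eps'$ and $d_i:=\E[h\mid x_i]\ge\tau/2$ for all $i$. Then there is a function $F$ with
\[
h/2\le F\le O(1)\,h,\qquad \E|F-1|\le\eps',\qquad \E[F\mid x_i]=1\quad(i=1,2,3).
\]
\end{lemma}

\begin{proof}
Consider triples $\varphi$ of functions $\varphi_i(x_i)$ with $\E[d_i\varphi_i]=0$. This space is preserved by the operator
\[
(P\varphi)_i=\E\bigl[h\textstyle\sum_{j\ne i}\varphi_j\bigm| x_i\bigr]/d_i .
\]
Clearly $\|P\varphi\|_\infty=O(\|\varphi\|_1)$. Writing $h=1-(1-h)$ and using $\E\varphi_j=\E[(1-d_j)\varphi_j]$ gives $\|P\varphi\|_1\le\eps'\|\varphi\|_\infty$. So $P^2$ has norm at most $\eps'$ with respect to $\|\cdot\|_\infty$.

The triple $\psi_i=1/d_i-1/\E h$ lies in our space, with $-\eps'\le\psi_i\le 2/\tau$ and $\|\psi\|_1\le\eps'$. Thus $\varphi=\psi-P\psi+P^2\psi-\cdots$ solves $\varphi+P\varphi=\psi$, and $\|\varphi-\psi\|_\infty\le\eps'$. Take $F=h\cdot(1/\E h+\varphi_1+\varphi_2+\varphi_3)$.
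\end{proof}

A coloring of a subset of $V$ is \emph{good} at a point if its classes have size $(1\pm\eps')k$, at most $\eps'k^3$ rainbow triples are even, and every vertex lies in at least $(\tau-\eps')k^2$ odd rainbow triples.

\begin{corollary}\label{rainbow}
A good coloring with three classes of size $m$ has at least $k^{2m}e^{-2k-\eps'k}$ factors that consist of rainbow triples.
\end{corollary}

\begin{proof}
Lemma~\ref{balance} gives weights $\mu=F/m^2$ on the odd rainbow triples, with $\partial\mu=\one$ and $D(\mu)\le\eps'$. Given a rainbow triple $x_1x_2x_3$, choose at random a rainbow triple $y_1y_2y_3$ and, for each $i$, a cross edge $e_i$ that misses class $i$. With probability at least $\tau^3/2$, these nine vertices are distinct from each other and from the $x_i$, and all of $x_ie_i$, $y_ie_i$ and $y_1y_2y_3$ are odd. The triples $y_ie_i$ then form an absorber. Apply Lemma~\ref{count}.
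\end{proof}

\section{Reduction to three clusters}\label{sec:red}

\subsection{Feasible demands}

For $p\in\R^2$, let $H_p$ consist of the triples that are odd at free points arbitrarily close to $p$, together with all triples containing $x$ if $p\in B_x$. Then $H_{p'}\subseteq H_p$ for all $p'$ sufficiently close to $p$. Apart from triples through a bounded set of vertices, $H_p$ is the set of odd triples at any free point within distance $2r$ of $p$.

\begin{definition}[Feasible demands]
A \emph{demand} is a vector $b\in[1-\delta,1+\delta]^V$. It is \emph{feasible at $p$} if there is a $\mu:H_p\to[0,L/k^2]$ with $\partial\mu=b$ and $D(\mu)\le\eta$.
\end{definition}

The feasible demands at $p$ form a convex set. We reserve a little weight on every odd triple. Let $\chi_S:\R^2\to[0,1]$ be continuous, equal to $0$ outside the region where $S$ is odd, and equal to $1$ at the points of that region whose distance from the image of $S$ is at least $r$. Put
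\[
\mu_0(S)=\zeta_0\chi_S(p)/k^2,\qquad b_0(p)=\one-\partial\mu_0,\qquad K=\{p: b_0(p)\text{ is feasible at }p\}.
\]
The set $K$ is compact.

\begin{proposition}\label{clusters}
Let $p\in K$. At every free point within distance $2r$ of $p$ there are a coloring of $V$ with classes of size $(1+O(L^2\gamma))k$, and a cochain that is $1$ on the cross edges and $0$ on the other edges, with $O(L\gamma)k^2$ exceptions.
\end{proposition}

\begin{proof}
Let $\mu$ show that $b_0(p)$ is feasible. Then $\partial(\mu+\mu_0)=\one$ and $D(\mu+\mu_0)\le\frac32\eta$.

Suppose that there are at least $\gamma n^4$ cliques or at least $\gamma n^5$ forks. By supersaturation, gadgets of one kind have positive density. The union of three disjoint gadgets has a factor: remove a marked edge from the first gadget and add its ends to the other two. By Lemma~\ref{gadget}(b), this factor is an absorber for every triple disjoint from it.

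Now apply Lemma~\ref{slide} with $E$ the set of all edges. Then apply Lemma~\ref{count} to $V'$ and $\mu+\mu_0$, after discarding the weights at a bounded number of vertices. The result contradicts \eqref{few}.

So there are few cliques and few forks. There are at least $k^3/(3L)$ odd triples, by the bound on the weights. Hence there is an odd triple $a_1a_2a_3$ such that, for all but $O(L\gamma)n^2$ pairs $x,y$, the set $\{a_1,a_2,a_3,x,y\}$ contains neither a clique nor a fork.

Give each $x$ a color $i$ such that replacing $a_i$ by $x$ yields an odd triple. Switch so that $\theta=1$ on the edges of $a_1a_2a_3$ and on the edges $xa_j$ with $j\ne i$. Take a nonexceptional pair $x,y$. If both have color $1$, then $\theta(xy)=0$, because $\{x,y,a_2,a_3\}$ is not a clique. If they have colors $1$ and $2$, then $\theta(xy)=1$, because $(x;a_2,y;a_1,a_3)$ is not a fork. The other cases are symmetric.

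Consequently the triples that are not rainbow have total weight $O(L^2\gamma)k$. This gives the class sizes.
\end{proof}

\subsection{The obstruction}

Let $\mathcal U$ be the set of pairs $(p,b)$ in which $b$ is a demand that is not feasible at $p$. Let $R=\{v\in\R^3:v_1+v_2+v_3=0\}$.

\begin{proposition}\label{obstruction}
There is a class $\omega\in H^1(\mathcal U;\Z/2)$ that is nonzero on the following loops.
\begin{itemize}
\item[\rm(a)] The point $p$ runs once around a large circle.
\item[\rm(b)] The point $p$ is fixed, within distance $r$ of $K$, and $b=b(v)$, where $v$ runs once around the unit circle of $R$ and
\[
\sum_x v_{c(x)}\,b(v)_x\ \ge\ \delta k/3
\]
for the coloring $c$ of Proposition~\ref{clusters}.
\end{itemize}
Moreover, every demand that satisfies the inequality in {\rm(b)} is infeasible at $p$.
\end{proposition}

\begin{proof}
We build a double cover over a space of measures and pull it back to $\mathcal U$.

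\emph{Step 1: The double cover.} A \emph{root} at $p\in\mathbb C$ is a choice of square roots $\rho(x)$ of all the numbers $f(x)-p$. An edge $xy$ is \emph{consistent} if it misses $p$ and continuation along it takes $\rho(x)$ to $\rho(y)$. At a free point, the indicator functions of the sets of inconsistent edges are exactly the cochains.

Let $\nu$ be a probability measure on $V$ with all weights below $1/10$. A root \emph{fits} $\nu$ if two independent $\nu$-random vertices span an inconsistent edge with probability less than $2/9$. Suppose that two fitting roots differ on a set of measure $s$. Every edge leaving that set is inconsistent for one of them, so $2s(1-s)<4/9$. Thus $s<1/3$ or $s>2/3$.

It follows that ``$s<1/3$'' is an equivalence relation on the fitting roots. If there are any, it has two classes, those of $\rho$ and of $-\rho$. Fitting roots extend to fitting roots for nearby $(p,\nu)$, and the relation is preserved. So the classes form a double cover of the space of pairs $(p,\nu)$ that have a fitting root.

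\emph{Step 2: From demands to measures.} By the minimax theorem, $(p,b)\in\mathcal U$ if and only if there is a \emph{certificate} $g\in\R^V$, meaning that
\begin{equation}\label{cert}
kD(\mu)+\langle g,\,b-\partial\mu\rangle>\eta k\qquad\text{for all }\mu:H_p\to[0,L/k^2].
\end{equation}
Certificates form a convex set, and each remains valid nearby. So they can be chosen continuously on $\mathcal U$, uniquely up to homotopy.

Let $g_0$ be the $\lceil\delta n\rceil$-th largest entry of $g$. Put $y_x=\exp\min(g_x-g_0,0)$, and let $\nu$ be proportional to $y$. The average $\bar y$ is at least $\delta$. Let $P$ be the probability that three independent $\nu$-random vertices form an odd triple, at a free point very close to $p$. We claim that $P<\frac29e^{-\eta/2}$.

Suppose not. Let $X=\{x:g_x>g_0\}$. If $\bar y\le1/4$, put $y'=y$; otherwise let $y'$ be $y$ multiplied by $4$ on $X$. On the odd triples define $\mu(S)=Ak^{-2}\prod_{x\in S}y'_x$, where $A$ is chosen to make the total weight $M=\frac13\sum_x b_x$. Since $y'\ge y$ and $6k^3/n^3\to2/9$,
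\[
\log A\ \le\ \eta/2+O(\delta)-3\log\bar y.
\]
In particular $\mu\le L/k^2$.

For vertices drawn in proportion to $y'$, the exchange rule shows that a fixed vertex and two random ones form an odd triple with at least $\frac13-o(1)$ times the probability for three random ones. Hence for $x\in X$,
\[
\partial\mu(x)\ \ge\ (1-o(1))\,M\,y'_x\Big/\sum_z y'_z\ \ge\ \tfrac43-O(\delta)\ \ge\ b_x .
\]
The entries of $b-\partial\mu$ sum to $0$, so $\langle g,b-\partial\mu\rangle\le\langle\log y,b-\partial\mu\rangle$.

If $y'\ne y$, then $A=O(1)$ and $\sum_{x\in X}\partial\mu(x)=O(\delta k)$. In either case, therefore,
\[
kD(\mu)\le M\log A+\langle\log y,\partial\mu\rangle+O(\delta k).
\]
Jensen's inequality gives $\langle\log y,b\rangle\le3M\log\bar y+O(\delta k)$. So the left side of \eqref{cert} is at most $\eta k/2+O(\delta k)$, a contradiction. This proves the claim.

Now choose a vertex that forms an odd triple with two $\nu$-random vertices with probability at most $P$, and continue a square root from it along its edges. The resulting root fits $\nu$. Indeed, all weights of $\nu$ are $o(1)$, so the special vertices are negligible. Let $\omega$ be the class of the pulled-back double cover.

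\emph{Step 3: The two loops.} Far from the drawing there is a root for which all edges are consistent. It changes sign around a large circle, which proves (a).

For (b), take $g_x=(15/\delta)\,v_{c(x)}$. Its sum over any rainbow triple is $0$, and $H_p$ has only $O(L\gamma)k^3$ other triples. So $|\langle g,\partial\mu\rangle|\le k$. Also $\langle g,b\rangle\ge5k$ and $D(\mu)\ge-2$. Thus $g$ is a certificate.

The measure $\nu$ is proportional to $e^{g}$, so a class with the smallest $v_i$ has negligible measure. Let $\rho$ be a root belonging to the cochain of Proposition~\ref{clusters}, with restrictions $\rho_1,\rho_2,\rho_3$ to the classes. The mass moves from class $1$ to class $2$, then to class $3$, and back to class $1$. Along the way, the roots that restrict to
\[
(\rho_1,-\rho_2),\qquad(-\rho_2,\rho_3),\qquad(\rho_3,-\rho_1)
\]
fit $\nu$, and consecutive ones are equivalent where we change between them. The sign has changed at the end.
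\end{proof}

\section{The case of three clusters}\label{sec:three}

Outside $K$, the map $p\mapsto(p,b_0(p))$ takes values in $\mathcal U$. We will continue it across $K$, leaving an even number of holes bounded by loops of type (b). In this section $\{i,j,l\}=\{1,2,3\}$ whenever these letters occur together.

\subsection{Frames}

\begin{definition}[Frames]
A \emph{frame} at a free point is a coloring $V=A_1\cup A_2\cup A_3$ with $|A_i|=(1\pm\eps)k$, with at most $\eps k^3$ even rainbow triples, and with at least two clean classes. A class is \emph{clean} if at most $\eps k^3$ odd triples have two or more vertices in it.
\end{definition}

Two frames at points of a small disc agree, after a unique renumbering of the classes, on all but $\eps'k$ vertices. Indeed, almost every pair in a clean class lies in at most $\eps'k$ odd triples, while almost every cross edge of the other frame lies in at least $k/2$. So a clean class is almost contained in a class of the other frame, and the two have almost the same size.

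For any coloring we measure the deviation from three clusters by two densities. Let $k^4Q_i$ be the number of cliques with colors $i,i,j,l$. Let $k^5F_i$ be the number of forks $(x;u,u';y,z)$ in which $uyz$ and $u'yz$ are rainbow and $x,u$ have the two colors other than $i$. Put
\[
m_i=F_i+\min(Q_j,Q_l).
\]

\begin{lemma}\label{noise}
Consider a coloring of $V$ with classes of size $(1\pm\eps')k$ and at most $\eps'k^3$ even rainbow triples.
\begin{itemize}
\item[\rm(a)] Some cochain equals $1$ on all but $\eps'k^2$ cross edges.
\item[\rm(b)] There are $\Omega(m_i)k^3$ odd triples with colors $j,j,l$, and likewise with colors $j,l,l$.
\item[\rm(c)] Suppose that the coloring is good, that its classes have size $(1\pm2\gamma)k$, and that all $m_i\le3\gamma$. Then it satisfies the conditions for a frame with $O(\gamma)$ in place of $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take an odd rainbow triple $a_1a_2a_3$ whose vertices and edges each lie in only an $\eps'$ fraction of even rainbow triples. Switch so that $\theta(xa_{i+1})=1$ for all $x$ of color $i$, with indices modulo~$3$. The odd triples $xa_{i+1}a_{i+2}$ give $\theta(xa_{i+2})=1$ for almost all such $x$. The odd triples through a single $a_i$ then give the claim.

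(b) A fork counted by $F_i$ contains an odd $4$-cycle with colors $j,l,j,l$. Splitting it along its two diagonals gives an odd triple of each kind. Cliques counted by $Q_j$ contain triples of the first kind, and those counted by $Q_l$ contain triples of the second.

(c) Choose $\theta$ to minimize the number $\beta k^2$ of \emph{bad} edges, the cross edges with $\theta=0$. By (a), $\beta\le\eps'$. Let $s,s'$ be the fractions of bad edges from a vertex to the two other classes. Minimality gives $s+s'\le1+\eps'$. Goodness gives $ss'+(1-s)(1-s')\ge\tau-\eps'$. Hence $s,s'\le1-\tau/3$.

Only $O(\beta)k$ vertices have $\max(s,s')>\tau/20$, and they span $O(\beta^2)k^2$ edges. So at least half of the bad edges $xu$ have an end $u$ that is not such a vertex. Choose at random $u'$ of the color of $u$, and $y,z$ of the other two colors. With probability at least $\tau/5$, none of $xu',uy,uz,u'y,u'z,yz$ is bad. Then $(x;u,u';y,z)$ is a fork. Therefore $\beta=O(F_1+F_2+F_3)=O(\gamma)$, and only $O(\gamma)k^3$ rainbow triples are even.

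For at least two indices $i$ we have $Q_i\le3\gamma$. An odd triple $uu'y$ with colors $i,i,j$ forms a clique with every $z$ of color $l$ for which $uyz$ and $u'yz$ are odd. So there are $O(\gamma)k^3$ such triples. By the exchange rule, the same bound holds for the odd triples inside class $i$.
\end{proof}

\subsection{Types of vertices}

Lay a regular triangular grid of side length $r/10$ over the plane, in general position with respect to $f$. Let $\Omega$ be the union of the grid triangles whose corners all have frames, and choose a frame at each of these corners. The set $\Omega$ is compact. By Proposition~\ref{clusters}, $K$ lies in its interior.

Nearby frames have matching classes, so the classes form a threefold cover of $\Omega$. We number them locally. All constructions below are independent of the numbering. In particular, $R$ and the triangle $\Delta$ with vertices $e_1,e_2,e_3\in\R^3$ define bundles over $\Omega$.

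For each grid triangle $t$ fix one corner, and use the frame and the parities at that corner. We say that, on $t$,
\begin{itemize}
\item $x$ \emph{has type $i$} if it forms an odd triple with at least $\tau k^2$ pairs in $A_j\times A_l$;
\item $x$ is \emph{mixed on $i$} if there are at least $3\tau k^4$ forks in $\{x\}\times A_i\times A_i\times A_j\times A_l$.
\end{itemize}
If the small disc centered at $t$ lies in $B_x$, we declare $x$ to have all types and to be mixed on all classes. By the exchange rule every vertex has a type. A vertex that is mixed on $i$ has the types $j$ and $l$.

\begin{lemma}\label{chain}
For each $x\in V$ there is an augmentation-preserving chain map $\phi_x$ modulo $2$ from $\Omega$ to $\Delta$, compatible with renumbering, that has the following property. On the faces of a grid triangle $t$, it uses the vertex $e_i$ only if $x$ has type $i$, the edge $e_je_l$ only if $x$ is mixed on $i$, and $\Delta$ itself only if $f(x)\in t$.
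\end{lemma}

\begin{proof}
At each grid point of $\Omega$ choose independently a random rainbow triple $a_1a_2a_3$. For each $t$ we require the following of the nine vertices chosen at its corners.
\begin{itemize}
\item They are distinct, differ from $x$, and are not special for the small disc centered at $t$. Each has the same color in the three frames.
\item All their rainbow triples are odd.
\item If $xa_ja_l$ is odd for one of the three chosen triples, then $x$ has type $i$.
\item If $(x;a_i,a_i';a_j,a_l)$ is a fork for two of the chosen triples, then $x$ is mixed on $i$.
\end{itemize}
Given the second condition, the last one does not depend on the order of the two triples. So the requirement fails with probability at most $9\tau+27\tau+\eps'<40\tau$. It is independent of the requirements for all but $12$ other triangles. Since $13e\cdot40\tau<1$, the Lov\'asz Local Lemma \cite{EL} gives a choice that works for every $t$.

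At a grid point, let $\phi_x$ be the sum of those $e_i$ for which $xa_ja_l$ is odd. There is an odd number of them.

For a grid edge, take a cochain at one end that equals $1$ on the cross edges among the six chosen vertices. It exists because their rainbow triples are odd and form a simply connected complex. Carry it to the other end, changing its value on an edge of $K_n$ whenever that edge is crossed. At each end put $s_i=\theta(xa_i)$, using the triple chosen there. Let the coefficient of $e_je_l$ be the change in $s_i$. This does not depend on the cochain. The coefficient of $e_i$ at either end is $1+s_j+s_l$, so $\phi_x$ commutes with the boundary on edges.

Now carry a cochain, normalized on all nine vertices, once around $t$. Each $\theta(xa_i)$ changes exactly when $f(x)\in t$. So we put $\phi_x(t)=\Delta$ in that case, and $\phi_x(t)=0$ otherwise.

It remains to check the edges that are used. Unless $x$ was declared mixed, no edge from $x$ to a chosen vertex meets $t$. A change in $s_i$ then means that $(x;a_i,a_i';a_j,a_l)$ is a fork.
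\end{proof}

Choose continuous functions $\kappa_{x,i}$ with values in $[0,1]$ that equal $1$ on the grid triangles where $x$ has type $i$, and vanish outside a thin neighborhood of them. Color $i$ is \emph{allowed} for $x$ at $p$ if $\kappa_{x,i}(p)>0$. We use fractional colorings and their imbalance:
\[
\Pi(p)=\{\pi\in\Delta^V:\pi_{x,i}\le\kappa_{x,i}(p)\},\qquad \ell(\pi)=\sum_x\pi_x-\tfrac n3\one\in R.
\]
The nonempty polytope $\Pi(p)$ varies continuously. So does the minimizer $\pi(p)$ of $|\ell(\pi)|^2+|\pi|^2/n$ on it, and
\begin{equation}\label{min}
|\ell(\pi(p))|\le|\ell(\pi)|+1\qquad\text{for all }\pi\in\Pi(p).
\end{equation}

We record three facts about allowed colors.

First, almost every vertex is allowed its color in the frame, so $|\ell(\pi(p))|\le\eps'k$. Almost every vertex of a clean class is allowed no other color. As two classes are clean, any fractional coloring with allowed colors and $|\ell|\le\eps'k$ is within $\ell_1$-distance $\eps'k$ of the frame.

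Second, if $i$ is allowed for $x$ at $p$, then $x$ forms a triple of $H_p$ with at least $(\tau-\eps')k^2$ pairs in $A_j\times A_l$.

Third, the declarations can be realized one at a time. Going around $f(x)$ within $B_x$ changes the values $\theta(xu)$ one by one, and changes nothing else. Take $\theta$ as in Lemma~\ref{noise}(a). At some moment half of the values with $u\in A_i$ equal $1$, up to rounding. Then $x$ really is mixed on $i$, and has the types $j$ and $l$. Hence an allowed coloring with $|\ell|\le\eps'k$ is good at a suitable free point. At the same point, any vertices that we leave uncolored and that are each mixed on a given class have their $\Omega(k^4)$ forks. Passing to this point affects only $O(k^2)$ triples.

Round $\pi(p)$ by coloring the vertices independently at random. With high probability the class sizes are within $o(k)$, and the densities $F_i,Q_i$ within $o(1)$, of their means. So there are continuous functions $m_i(p)$ that agree with the densities $m_i$ of a typical rounding up to $o(1)$. Choose continuous $\lambda_i(p)\in[0,1]$, equal to $0$ if $m_i(p)\le\gamma$ and equal to $1$ if $m_i(p)\ge2\gamma$. Put
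\[
I(p)=\{i:\lambda_i(p)>0\},\qquad \sigma(p)=\zeta k\sum_i\lambda_i(p)\bigl(e_i-\tfrac13\one\bigr).
\]

\subsection{Colorings that cannot occur}

\begin{lemma}\label{hit}
Let $p$ lie in a grid triangle $t\subseteq\Omega$, with $|\ell(\pi(p))|\le2\zeta k$. Let $X\subset V$ have at most two elements, each $x\in X$ being mixed on a class $i(x)$ on $t$. Then $V\setminus X$ has no allowed coloring whose class sizes $a_j=(1\pm2\zeta)k$ satisfy
\[
a_j-|\{x\in X:i(x)=j\}|\ \ge\ k+1-|X|\qquad\text{for all }j\notin I(p).
\]
\end{lemma}

\begin{proof}
Suppose that $c$ is such a coloring. Compare it with a typical rounding $c_0$ of $\pi(p)$, drawing an arc from $c_0(x)$ to $c(x)$ for each vertex on which they differ. Undoing the changes along a directed cycle preserves the class sizes. So we may assume that there is no directed cycle. Then $c$ and $c_0$ differ on $O(\zeta k)$ vertices. Work at a free point where $c$ is good and the vertices of $X$ have their forks. There $m_i\ge\gamma/2$ for $i\in I(p)$.

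We record color counts modulo $\one$. By supersaturation, each $x\in X$ lies in a gadget of the second kind whose other vertices have color count $e_{i(x)}$. If $|X|<2$, summing the inequalities shows that $I(p)$ contains some $i$. We then find $2-|X|$ further gadgets, each using up the color count $\one-e_i$.
\begin{itemize}
\item If $F_i\ge\gamma/4$, take a gadget of the second kind built from the forks counted by $F_i$.
\item Otherwise $Q_j,Q_l\ge\gamma/4$. Take a gadget of the first kind with $8,4,5$ vertices of colors $j,l,i$. Also set aside two odd triples with colors $l,l,i$. The total count is $8,8,7$.
\end{itemize}
All these sets can be chosen disjoint.

The remaining color count is now represented by a vector with sum $3(k-1)$ whose entries outside $I(p)$ are at least $k-1$. Removing a triple with colors $j,j,l$ changes it by $e_i-e_j$. So we can equalize the classes by removing $s=O(\zeta k)$ such triples, always with $i\in I(p)$.

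By Lemma~\ref{noise}(b) there are $\Omega(\gamma)k^3$ odd triples to choose from at each step. This gives at least $(\Omega(\gamma)k^2)^s$ unordered choices. What remains is a good coloring with classes of size $k-s-O(1)$, to which Corollary~\ref{rainbow} applies. Different choices give different factors, since the chosen triples are not rainbow. Thus the complement of the two gadgets has at least $k^{2k}e^{-2k-\eps'k}$ factors. By Corollary~\ref{two}, this contradicts \eqref{few}.
\end{proof}

Let $\Psi(p,\pi)=\ell(\pi)+\sigma(p)$. A section of the plane bundle $R$ that has no zero on $\partial\Omega$ has an \emph{index} in $\Z/2$. This is the value on $[\Omega]$ of the pulled-back Thom class, or equivalently the parity of the number of zeros of a generic perturbation.

\begin{proposition}\label{index}
We have $|\Psi(p,\pi)|\ge\zeta k/10$ for all $p\in\partial\Omega$ and $\pi\in\Pi(p)$. The section $\Psi(p,\pi(p))$ has index $0$.
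\end{proposition}

\begin{proof}
\emph{Step 1: The boundary.} Suppose that $|\Psi(p,\pi)|<\zeta k/10$ with $p\in\partial\Omega$. Then $|\ell(\pi)|\le\zeta k$, and \eqref{min} gives $|\ell(\pi(p))|\le2\zeta k$.

If all $\lambda_i(p)<1$, then Lemma~\ref{noise}(c) applies to a typical rounding of $\pi(p)$. That rounding is a frame at all grid points near $p$, contrary to $p\in\partial\Omega$. So some $\lambda_i(p)=1$. Then $\ell(\pi)_j\ge\zeta k/5$ for all $j\notin I(p)$. A typical rounding of $\pi$ contradicts Lemma~\ref{hit} with $X=\emptyset$.

\emph{Step 2: A multivalued section.} Apply the iterated Alexander--Whitney diagonal to $[\Omega]$, followed by $\mathrm{id}\otimes\bigotimes_x\phi_x$. The result is a $2$-chain $\Phi$ modulo $2$ in the bundle with fiber $\Delta^V$. It projects to $[\Omega]$, and its boundary lies over $\partial\Omega$.

Each cell of $\Phi$ is the product of a face of a grid triangle $t$ with a face $C=\prod_x C_x$ of $\Delta^V$. Here $\dim C\le2$, and the faces $C_x$ are as in Lemma~\ref{chain}. So $C\subseteq\Pi(p)$ for $p\in t$. Move $\Phi$ linearly in each fiber to $\pi(p)$. By Step~1, no zero of $\Psi$ is met over $\partial\Omega$. It therefore suffices to show that $\Psi$ has no zero on $\Phi$.

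\emph{Step 3: There is no zero.} Suppose that $\Psi(p,\pi)=0$ with $p\in t$ and $\pi\in C$. Again $|\ell(\pi(p))|\le2\zeta k$. The entries of $a=\sum_x\pi_x$ outside $I(p)$ are equal to each other and are at least $k+\frac13$. There are three cases.
\begin{enumerate}
\item $|I(p)|\ge2$. Some vertex of $C$ is a coloring with $a_j\ge k+1$ for the index $j\notin I(p)$, if there is such an index. This contradicts Lemma~\ref{hit} with $X=\emptyset$.

\item $|I(p)|=1$, say $I(p)=\{3\}$. Move $a$ in the direction $(1,1,-2)$ as far as possible within the polygon $\sum_xC_x$. It is then the image of a point on a vertex or an edge of $C$, and still $a_1=a_2\ge k+\frac13$.

If that point is a vertex of $C$, then $a_1=a_2\ge k+1$, and we take $X=\emptyset$. Otherwise exactly one vertex $x$ is colored fractionally. Since $a_1=a_2$, it lies on the edge $e_1e_2$, so $x$ is mixed on $3$. The other vertices give at least $k$ to each of the classes $1$ and $2$, and we take $X=\{x\}$. Both alternatives contradict Lemma~\ref{hit}.

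\item $I(p)=\emptyset$. Then $a=(k+\frac13)\one$ has no integral entry. One possibility is that two factors $C_x,C_y$ are different edges of $\Delta$, so that $x$ and $y$ are mixed on different classes $i$ and $j$. The other vertices then give $k,k,k-1$ to the classes $i,j,l$. This contradicts Lemma~\ref{hit} with $X=\{x,y\}$.

The other possibility is that some $C_x=\Delta$. Then $f(x)\in t$, and $V\setminus\{x\}$ has a coloring with classes of size $k$ that is good at $f(x)$. Each factor given by Corollary~\ref{rainbow}, together with $\{x\}$, is an odd winding partition. This contradicts \eqref{few}.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of the main theorem}

For $p\in\Omega$ and $b\in\R^V$, let $\xi(p,b)$ be the orthogonal projection of $\sum_xb_x\pi_x(p)$ to $R$.

\begin{lemma}\label{feasible}
Let $b$ be a demand with $\xi(p,b)+s\,\sigma(p)=0$ for some $s\in[0,1]$. Then $b$ is feasible at $p$.
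\end{lemma}

\begin{proof}
Give the colored vertex $(x,i)$ the mass $b_x\pi_{x,i}(p)$. For each $i\in I(p)$, put the total weight $s\zeta k\lambda_i(p)/3$ on the triples of $H_p$ colored $j,j,l$, and the same weight on those colored $j,l,l$. Distribute it in proportion to the product of the three entries of $\pi(p)$. By Lemma~\ref{noise}(b), this uses a fraction $O(\zeta/\gamma)$ of the mass of each colored vertex, and gives each triple weight $O(\zeta/\gamma)/k^2$.

By hypothesis, the masses that remain in the three colors have a common total $m$. Normalize them to probability measures $\nu_1,\nu_2,\nu_3$. Since $\pi(p)$ is close to the frame and uses only allowed colors, Lemma~\ref{balance} applies to the indicator function of $H_p$. The weights $mF\cdot(\nu_1\otimes\nu_2\otimes\nu_3)$ use up the remaining masses exactly.

Forgetting the colors gives weights $\mu$ on $H_p$ with $\partial\mu=b$ and $k^2\mu=O(1)$. All but $\eps'k$ of the weight lies on triples with $k^2\mu=1+O(\delta)$. So $D(\mu)\le O(\delta)\le\eta$.
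\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\xi(p)=\xi(p,b_0(p))$. By Lemma~\ref{feasible}, $\xi+s\sigma$ has no zero on $\Omega\setminus K$ for $0\le s\le1$. Moreover, $\xi+\sigma$ differs from $\Psi(p,\pi(p))$ by $O(\zeta_0k)$. So $\xi$ has index $0$, by Proposition~\ref{index}.

Choose a compact polygonal neighborhood $K'$ of $K$, in the interior of $\Omega$ and within distance $r$ of $K$. Perturb $\xi$ in the interior of $K'$ so that it has finitely many zeros, all nondegenerate. Their number is even.

Since $\pi(p)$ is close to the frame, the linear map $R\to R$ given by $v\mapsto\xi\bigl(p,(\langle\pi_x(p),v\rangle)_x\bigr)/k$ is within $\eps'$ of the identity. Correcting by its inverse, we obtain linear maps $\Lambda_p:R\to\R^V$, continuous in $p$, with
\[
\xi(p,\Lambda_pv)=kv,\qquad\|\Lambda_pv\|_\infty\le(1+\eps')|v|.
\]
For $p\in K'$ and a unit vector $v$, put $b(p,v)=b_0(p)+\frac\delta2\Lambda_pv$. The coloring of Proposition~\ref{clusters} is a frame, so it is close to $\pi(p)$. Hence $b(p,v)$ satisfies the inequality in Proposition~\ref{obstruction}(b), and is infeasible at $p$.

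For $p\in\partial K'$, the demand $b_0(p)-\Lambda_p\xi(p)/k$ is feasible by Lemma~\ref{feasible}, whereas $b_0(p)$ is not. By convexity, no demand on the segment from $b_0(p)$ to $b(p,\xi(p)/|\xi(p)|)$ is feasible.

Take a large disc and remove tiny discs around the zeros of $\xi$. Use the demand $b_0(p)$ outside $K'$, the demand $b(p,\xi/|\xi|)$ inside $K'$, and the segments just described on a collar inserted along $\partial K'$. This maps a compact surface to $\mathcal U$.

The boundary of the surface consists of one loop of type (a) and an even number of loops homotopic to loops of type (b). By Proposition~\ref{obstruction}, $\omega$ takes the value $1$ on this boundary, which is impossible. So \eqref{few} is false.
\end{proof}

\end{document}
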